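# Non-equilibrium and steady-state fluctuations of non-gradient lattice gases in one dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider one-dimensional nearest-neighbour exclusion processes with arbitrary positive, finite-range rates that are reversible for the Bernoulli measures. We assume no gradient condition, duality, monotonicity or integrability. We prove that the density fluctuations around a smooth solution of the nonlinear hydrodynamic equation converge to the Ornstein–Uhlenbeck process predicted by fluctuating hydrodynamics. For the system driven by reservoirs of arbitrary densities, we prove a central limit theorem for the steady state, with Spohn's long-range covariance. The main new ingredients are a decay estimate for Varadhan's corrector and a bounded corrector that works at all densities.

## 1. Introduction

### 1.1 The model

Let $c_0:\{0,1\}^{\mathbb Z}\to(0,\infty)$ depend only on the $\eta_z$ with $|z|\le r_0$ and $z\ne0,1$, where $r_0\ge1$. Let $c_x$ be its translate by $x$. Write $\eta^x$ for $\eta$ with $\eta_x,\eta_{x+1}$ exchanged, and put
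$$\nabla_xF(\eta)=F(\eta^x)-F(\eta),\qquad s_x=\eta_x-\eta_{x+1},\qquad L=\sum_xc_x\nabla_x .$$
The model is *gradient* if the current $c_xs_x$ is the discrete gradient of a local function. Generic rates, for example $c_0=1+\eta_{-1}\eta_2$, are not.

Let $\nu_\rho$ be the Bernoulli measure, $\chi(\rho)=\rho(1-\rho)$, and $\tau_x$ the shift. The diffusion coefficient and the mobility are
$$D(\rho)=\frac1{2\chi(\rho)}\inf_{\phi\text{ local}}E_{\nu_\rho}\Big[c_0\Big(s_0+\nabla_0\sum_x\tau_x\phi\Big)^2\Big],\qquad\sigma=\chi D. \tag{1.1}$$
The function $D$ is positive and belongs to $C^\infty[0,1]$ [3]. Put $\Pi(\rho)=\int_0^\rho D$.

We run the process with generator $n^2L_n$ in two geometries.

* **Ring.** The sites are $\mathbb Z/n\mathbb Z$ and $L_n=L$. The test functions are $\mathcal T=C^\infty(\mathbb R/\mathbb Z)$.
* **Open system.** The sites are $1,\dots,n$, and exterior sites count as empty in the rates. In addition to the exchanges, $\eta_1$ flips at rate $n^{-\theta}[\alpha(1-\eta_1)+(1-\alpha)\eta_1]$, and $\eta_n$ flips likewise with $\beta$. Here $\alpha,\beta\in(0,1)$ are arbitrary and $0\le\theta<1/2$. The usual reservoirs have $\theta=0$. We take $\mathcal T=C_c^\infty(0,1)$.

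### 1.2 Results

Let $\rho:[0,T]\times[0,1]\to(0,1)$ be a $C^\infty$ solution of
$$\partial_t\rho=\partial_y(D(\rho)\partial_y\rho),$$
periodic on the ring and with boundary values $\alpha,\beta$ in the open system. Let $\nu^n_t$ be the product measure with densities $\rho(t,x/n)$, let $\mu^n_t$ be the law of the process, and set
$$Y^n_t(F)=n^{-1/2}\sum_xF(x/n)\big(\eta_x(t)-\rho(t,x/n)\big).$$
Let $G_s=P_{s,t}F$ solve $\partial_sG+D(\rho)G''=0$ with $G_t=F$, under periodic or zero Dirichlet conditions.

**Theorem A.** *Suppose that the relative entropy satisfies $H(\mu_0^n|\nu_0^n)=o(\sqrt n)$. Then $\sup_{t\le T}H(\mu^n_t|\nu^n_t)=o(\sqrt n)$.*

*Suppose also that $Y_0^n\to Y_0$ in law in the dual of some Sobolev space $H^k$. Then, jointly for any finitely many $F\in\mathcal T$, the processes $Y^n_\cdot(F)$ converge in law in the Skorokhod topology to*
$$Y_t(F)=Y_0(P_{0,t}F)+\int_0^t\!\!\int_0^1\sqrt{2\sigma(\rho(s,y))}\;\partial_yP_{s,t}F(y)\;W(ds,dy),$$
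*where $W$ is a space-time white noise independent of $Y_0$.*

Thus $Y$ solves $\partial_tY=\partial_y^2(D(\rho)Y)-\partial_y(\sqrt{2\sigma(\rho)}\,\dot W)$.

For the open system, define the stationary profile by $\Pi(\bar\rho(y))=(1-y)\Pi(\alpha)+y\Pi(\beta)$. Let $\mathcal A=D(\bar\rho)\partial_y^2$ with Dirichlet conditions.

**Theorem B.** *For all $\alpha,\beta\in(0,1)$, under the stationary measure of the open system, the field $(Y^n(F))_{F\in\mathcal T}$ centred at $\bar\rho$ converges in finite-dimensional distributions to the centred Gaussian field with covariance*
$$\int_0^1\chi(\bar\rho)FG\,dy+\int_0^\infty\!\!\int_0^1\partial_y^2[\sigma(\bar\rho)]\;(e^{t\mathcal A}F)(e^{t\mathcal A}G)\,dy\,dt. \tag{1.2}$$
*Moreover, the stationary current satisfies $nE[c_xs_x]=\Pi(\alpha)-\Pi(\beta)+o(n^{-1/2})$.*

For $c_0\equiv1$, the second term in (1.2) is the familiar $-(\beta-\alpha)^2\int F(-\Delta)^{-1}G$.

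The restriction $\theta<1/2$ is needed for this centring. Already for $c_0\equiv1$, the stationary mean differs from $\bar\rho$ by order $n^{\theta-1}$ [10]. We do not treat slower reservoirs, higher dimensions or non-product Gibbs measures.

### 1.3 Previous work

Deriving fluctuating hydrodynamics out of equilibrium is a long-standing problem; see [23, Conjecture II.3.6] and [14, Chapter 11].

*Time-dependent fluctuations.* Apart from models with duality or another exact structure, the main results are the following. Chang and Yau [4] treated one-dimensional gradient Ginzburg–Landau models. Jara and Menezes [13] treated weakly asymmetric simple exclusion in $d\le3$. Landim and Sethuraman [18] recently treated gradient speed-change exclusion on the torus in $d\le3$, under the same entropy hypothesis as ours. They list the non-gradient case as open.

*Steady states.* Spohn [22] predicted the long-range covariance. The central limit theorem is known for simple exclusion [16], and Gonçalves, Jara, Menezes and Neumann [10], our starting point, proved it with slow reservoirs. It is also known for other conservative models with closed correlation equations or explicit steady states, for example [11, 21], and for a reaction-diffusion model close to equilibrium [9]. For conservative models without such structure, the law of large numbers was known [6, 15].

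*Non-gradient models.* For our model, the hydrodynamic limit is due to Funaki, Uchiyama and Yau [8], following Varadhan [24] and Quastel [20]. Equilibrium fluctuations are due to Funaki [7a]. Funaki, Gu and Wang [7b] obtained a small, unspecified algebraic rate in the hydrodynamic limit and for the finite-volume mobility. Proposition 5.1 gives the rate $\ell^{-1+\varepsilon}$ for the latter in dimension one, locally uniformly in the density.

To our knowledge, Theorem A is the first fluctuation theorem around a non-constant profile for a general class of non-gradient models. Theorem B appears to be new even for gradient speed-change exclusion.

### 1.4 Method

Varadhan's method replaces the current by $D(\rho)s_x$ up to an error that is $o(1)$ on the hydrodynamic scale. Out of equilibrium, the fluctuation scaling multiplies this error by $\sqrt n$. We therefore need a much more precise replacement.

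Section 3 proves decay of the corrector. It uses the orthogonal expansion employed in [3, 17], Tartar's oscillating test functions, and a compactness argument in the style of Avellaneda and Lin [1]. Sections 4–6 deduce a replacement with error $\ell^\varepsilon$ on a whole block of $\ell\approx n^{0.51}$ sites. There are only $n^{0.49}$ blocks, so Yau's relative entropy method [25] gives an $o(\sqrt n)$ bound (Section 7). A nonlinear $H^{-1}$ estimate, related to the one in [4], handles the steady state (Section 8). Section 9 proves the theorems.

## 2. Conventions

Throughout, $K$ is an arbitrary compact subset of $(0,1)$. We write $a\lesssim b$ for $|a|\le Cb$. On an interval of length $\ell$, we write $a\preceq b$ if $|a|\le C_{\varepsilon,K}\,\ell^\varepsilon b$ for every $\varepsilon>0$ and all densities in $K$. In a sum over bonds, "$x\in\Lambda$" means $x,x+1\in\Lambda$. Put
$$\Gamma(F,G)=\sum_xc_x\nabla_xF\,\nabla_xG,\qquad\Gamma(F)=\Gamma(F,F).$$

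Let $\Lambda$ be an interval of $\ell$ sites. Let $\langle\cdot\rangle$ be the uniform measure on its configurations of density $m$, and $\|\cdot\|$ the $L^2$ norm. Set
$$\mathcal E(F)=\sum_{x\in\Lambda}\|\nabla_xF\|^2,\qquad\|V\|_{-1}=\sup\{\langle VF\rangle:\mathcal E(F)\le1\}.$$
A function $\xi_x$ is *odd* if $\xi_x(\eta^x)=-\xi_x(\eta)$. Then $\langle\xi_xF\rangle=-\frac12\langle\xi_x\nabla_xF\rangle$. By duality,
$$4\|V\|_{-1}^2=\min\Big\{\sum_x\|\xi_x\|^2:V=\sum_{x\in\Lambda}\xi_x,\ \xi_x\text{ odd}\Big\}.\tag{2.1}$$
The same holds under $\nu_\rho$. We use three standard facts.

* **(S1)** $\|F-\langle F\rangle\|^2\le C\ell^2\mathcal E(F)$, uniformly in $m$ [20].
* **(S2)** The density of a subinterval of $j$ sites is sub-Gaussian around $m$ with variance parameter $C/j$. If $|a_x|\le1$, then $\sum a_x(\eta_x-m)$ is sub-Gaussian with variance parameter $C\ell$ [12].
* **(S3)** The marginal of $\langle\cdot\rangle$ on $j\le\ell/2$ sites is within total variation distance $Cj/\ell$ of $\nu_m$ [5]. For $m\in K$, its density with respect to $\nu_m$ is at most $C_K$, by Stirling's formula.

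## 3. Decay of the corrector

In this section $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\nu_\rho)$, and $R$ is dyadic.

### 3.1 Shapes

Let $\omega_x=(\eta_x-\rho)/\sqrt{\chi(\rho)}$ and $\omega_A=\prod_{x\in A}\omega_x$. Expand $F=\sum_AF(A)\omega_A$ in this orthonormal basis. Then $\nabla_xF=(\omega_x-\omega_{x+1})\partial_xF$, where
$$\partial_xF(B)=F(B\cup\{x+1\})-F(B\cup\{x\}),\qquad x,x+1\notin B.$$

A *shape* is a finite subset of $\mathbb Z$ with at least two points, modulo translations. Its *degree* is its cardinality. Shapes form a graph in which each nonempty finite $B\subset\mathbb Z\setminus\{0,1\}$ is an edge from $B\cup\{0\}$ to $B\cup\{1\}$. The shapes of a given degree form one connected component. We regard functions on shapes as translation-invariant functions on sets, equal to zero on sets with fewer than two points.

Let $\mathcal G$ be the $L^2$ closure of the gradients $\partial_0v$ of finitely supported functions on shapes. Formula (1.1) reads
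$$D=\min_{g\in\mathcal G}\,(1+g,c_0(1+g)).$$
Let $g$ be the minimizer and $q=c_0(1+g)$. Then $q\perp\mathcal G$ and $q(\emptyset)=D$. Since $g$ is a limit of gradients, $g=\partial_0w$ for a function $w$ on shapes, unique up to one constant in each degree. Write $g_x,q_x$ for the translates. Orthogonality gives
$$\sum_x(q_x,\partial_xF)=0\qquad\text{for every local }F.\tag{3.1}$$

Put $|B|_*=\operatorname{diam}(B\cup[-r_0,r_0])$. This exceeds the diameters of the two ends of the edge $B$ by at most $2r_0$. Multiplication by $c_0$ alters $B$ only inside $[-r_0,r_0]$. It therefore commutes with multiplication of the coefficients by any function of $|B|_*$. In particular, with
$$N(R)=\|g\,1_{|B|_*\ge R}\|,$$
we have $\|q\,1_{|B|_*\ge R}\|\lesssim N(R)$ for $R>2r_0$. Finally, let $\|v\|_R$ be the $\ell^2$ norm of $v$ over shapes with diameter in $[R/2,R]$.

**Theorem 3.1.** *Let $1/2<\gamma<1$. For a suitable choice of the constants in $w$,*
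$$N(R)+R^{-1}\|w\|_R\le C_{\gamma,K}R^{-\gamma}\qquad(\rho\in K).\tag{3.2}$$

### 3.2 Two lemmas

For an interval $Q$ of $\ell$ sites, put $\|\partial F\|_Q^2=\sum_{x\in Q}\|\partial_xF\|^2$ and
$$\operatorname{err}_Q(\Psi)=\sup_{\|\partial F\|_Q\le1}\Big|\sum_{x\in Q}\big(c_x(1+\partial_x\Psi)-D,\ \partial_xF\big)\Big|.$$

**Lemma 3.2.** *There are mean-zero functions $\Psi$, depending only on sites of $Q$ at distance more than $2r_0+1$ from $Q^c$, with the following properties.*

*(a) For fixed $\rho$, one can achieve $\operatorname{err}_Q(\Psi)=o(\sqrt\ell)$.*

*(b) If (3.2) holds, one can achieve $\operatorname{err}_Q(\Psi)\lesssim\log\ell$ and $\|\Psi\|^2\lesssim\ell^{3-2\gamma}$.*

*Proof.* Only $O(1)$ rates $c_x$, $x\in Q$, depend on sites outside $Q$, and $\partial_x\Psi=0$ at those bonds. At an additive cost $O(1)$, we may therefore assume that $F$ depends only on $Q$. We may also assume that, in each degree, the coefficients of $F$ have average zero over the subsets of $Q$. Subtracting this average does not change $\partial_xF$.

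For every subinterval $Q'$ of length $R'$ we claim that
$$\Big(\sum_{A\subset Q',\,|A|\ge2}F(A)^2\Big)^{1/2}\lesssim R'\log(2+\ell/R')\,\|\partial F\|_Q.\tag{3.3}$$
Take nested intervals $Q'=Q_0\subset Q_1\subset\dots\subset Q_J=Q$ whose lengths double, except at the last step. Let $a_j$ be the average of the degree-$k$ part $F_k$ over the $k$-subsets of $Q_j$. By (S1), applied to these subsets,
$$\binom{2^jR'}k^{1/2}|a_j-a_{j+1}|\lesssim2^jR'\|\partial F_k\|_Q .$$
For $k\ge2$ we have $\binom{2^jR'}k\ge4^j\binom{R'}k$. Sum over $j$, use $a_J=0$ and (S1) on $Q_0$, and then sum the squares over $k$. This proves (3.3).

Define the cutoff
$$\vartheta(A)=\min\Big\{1,\Big(\frac{\operatorname{dist}(A,Q^c)}{\operatorname{diam}A+2r_0}-1\Big)_+\Big\}\quad(|A|\ge2),$$
and set $\vartheta(A)=0$ for $|A|\le1$. With $A=B\cup\{x\}$ and $A'=B\cup\{x+1\}$,
$$\partial_x(F-\vartheta F)(B)=(1-\vartheta(A'))\,\partial_xF(B)-(\vartheta(A')-\vartheta(A))F(A).\tag{3.4}$$

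Group the pairs $(x,B)$ with $B\neq\emptyset$ by the scale $R\le|B-x|_*<2R$, putting all scales $R\ge\ell$ in one group. At scale $R$, both terms in (3.4) vanish unless $x$ is within $CR$ of an end of $Q$. The factor $\vartheta(A')-\vartheta(A)$ is $O(1/R)$. It vanishes unless $A$ lies within $CR$ of that end and the move changes $\min A$ or $\max A$. There are at most four such moves for each $A$.

Apply (3.1) to $\vartheta F$ and use (3.3), (3.4) and $q(\emptyset)=D$. This gives
$$\Big|\sum_{x\in Q}(q_x-D,\partial_xF)\Big|\lesssim\|\partial F\|_Q\sum_{R\le2\ell}\sqrt R\,\log(2+\ell/R)\,\|q1_{|B|_*\ge R}\|.\tag{3.5}$$
The last sum is $o(\sqrt\ell)$ because $q\in L^2$. Under (3.2) it is $O(\log\ell)$.

For a function $v$ on shapes, (3.4) also gives
$$\sum_{x\in Q}\|\partial_x(v-\vartheta v)\|^2\lesssim\sum_{R\le2\ell}\Big(R\,\|\partial_0v\,1_{|B|_*\ge R}\|^2+R^{-1}\|v1_{\operatorname{diam}\le2R}\|^2\Big).$$
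This is bounded in $\ell$ if $v$ is finitely supported. Under (3.2) it is also bounded for $v=w$.

Take $\Psi=\vartheta v$. Replacing $q_x$ by $c_x(1+\partial_x\Psi)$ in (3.5) costs at most $(C_v+C\sqrt\ell\,\|g-\partial_0v\|)\|\partial F\|_Q$. For (a), let $\partial_0v$ approximate $g$. For (b), take $v=w$ and note that $\|\Psi\|^2\le\ell\|w1_{\operatorname{diam}\le\ell}\|^2$. ∎

**Lemma 3.3.** *If $v$ is finitely supported on shapes of degree $k\ge10$, then*
$$\|v1_{\operatorname{diam}\le R}\|^2\le Ck^{-1}R^2\|\partial_0v\|^2,$$
*with $C$ universal.*

*Proof.* For a shape $\{x_1,\dots,x_k\}$ with mean $\bar x$, let $V=kR^2+\sum(x_i-\bar x)^2$. The move $x_i\to x_i\pm1$ changes $V$ by $\pm2(x_i-\bar x)+1-1/k$, which is at most $V/2$ in absolute value.

These $2k$ increments sum to $2k-2$, and their squares sum to at most $8V$. The two moves forbidden by an adjacent pair have increments summing to $-2/k<0$. Since $\log(1+s)\ge s-s^2$ for $|s|\le1/2$, the graph Laplacian of $\log V$ is at least $(2k-10)/V\ge k/V$. The squared increments of $\log V$ sum to at most $32/V$.

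Summation by parts now gives
$$k\sum v^2/V\le C\|\partial_0v\|\Big(\sum v^2/V\Big)^{1/2}.$$
Finally, $V\le2kR^2$ when the diameter is at most $R$. ∎

By Lemma 3.3, in degrees $k\ge10$ we may take $w$ to be the pointwise limit of finitely supported $v_j$ with $\partial_0v_j\to g$. The lemma then applies to $w$ plus any finitely supported function.

### 3.3 Proof of Theorem 3.1

Suppose that $R^\gamma N(R)$ is unbounded over $R$ and $\rho\in K$. Since $N\le C$, there is a sequence of pairs $(\rho,R)$ with $\rho\to\rho_\infty$, $R\to\infty$ and $N(R)>0$, along which
$$N(R')\le(R/R')^\gamma N(R)\qquad\text{for all }R'\le R.\tag{3.6}$$
All limits below are along this sequence.

**Step 1: an energy inequality.** Let $\zeta_R$ equal $0$ on $[0,R/2]$, equal $1$ on $[R,\infty)$, and be affine in between. Let $a$ be constant in each degree. The function $\zeta_R(\operatorname{diam})(w-a)$ differs from $w-a$ on finitely many shapes, so its gradient is orthogonal to $q$.

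Expand this gradient as in (3.4), and replace $\zeta_R(\operatorname{diam})$ by $\zeta_R(|B|_*)$ at a cost $O(1/R)$. The latter multiplier commutes with $c_0$, so $(q,\zeta_Rg)\ge(\min c_0)N(R)^2$. Hence
$$N(R)^2\lesssim R^{-1}N(R/2)\big(N(R/2)+\|w-a\|_R\big).$$
By (3.6), for large $R$,
$$N(R)\le C_1R^{-1}\|w-a\|_R,\tag{3.7}$$
where $C_1$ depends only on $c_0$. We shall contradict this.

**Step 2: high degrees.** Let $N_+(R)=R^{-1}\|w1_{|A|>k_0}\|_R$, where $k_0\ge10$. Lemma 3.3 applied to $\zeta_{R'/2}w$ gives, for every $R'$,
$$N_+(R')\le Ck_0^{-1/2}\big(N(R'/4)+N_+(R'/2)\big).\tag{3.8}$$
Also $N_+(R')=0$ for $R'<k_0$. Iterating and using (3.6), we get $N_+(R)\le Ck_0^{-1/2}N(R)$ for large $k_0$. Fix $k_0$ so large that $N_+(R)\le N(R)/(2C_1)$.

**Step 3: the flux is weakly $D$ times the gradient.** Fix $2\le k\le k_0$. Let $\Theta$ be smooth and compactly supported in $\{y_1<\dots<y_{k-1},\ y_i\ne0\}$. Put $\Theta_R(B)=\Theta(B/R)$ for $|B|=k-1$. We claim that
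$$(q-Dg,\Theta_R)=o\big(R^{(k-1)/2}N(R)\big).\tag{3.9}$$

Given $\varepsilon>0$, use Lemma 3.2(a) to fix $Q\ni0$ and $\Psi$ with $\operatorname{err}_Q(\Psi)<\varepsilon\sqrt\ell$ at density $\rho_\infty$. Let $Q^*$ be the $r_0$-neighbourhood of $Q$. The supremum defining $\operatorname{err}_Q$ may be restricted to functions of $Q^*$. It is then the norm of a linear form on a fixed finite-dimensional space, with coefficients continuous in $\rho$. So the same coefficients $\Psi(A)$ satisfy the bound near $\rho_\infty$.

For $B$ in the support of $\Theta_R$, test with $F_B=\sum_{A\subset Q^*}w(A\cup B)\omega_A$:
$$\Big|\sum_{x\in Q}(q_x-Dg_x)(B)+\sum_{x\in Q}\sum_A\partial_x\Psi(A)\,q_x(A\cup B)\Big|\le\varepsilon\sqrt\ell\,\|\partial F_B\|_Q .$$
Multiply by $\Theta_R(B)$ and sum over $B$. Write $\mathcal N=R^{(k-1)/2}N(R)$. By Cauchy–Schwarz and (3.6), the three parts behave as follows.

* The right side contributes at most $C_\Theta\,\varepsilon\ell\,\mathcal N$.
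* The first sum contributes $(\ell-1)(q-Dg,\Theta_R)+O(\mathcal N/R)$, by smoothness of $\Theta$.
* The second sum is the contribution of the bonds of $Q$ to (3.1), for the local function $F(A\cup B)=\Psi(A)\Theta_R(B)$. The other bonds move a point of $B$. They give $O(R^{k-1})$ coefficients of size $O(1/R)$, paired with coefficients of $q$ at scale $R$. Each coefficient of $q$ occurs boundedly often, because $A$ is a nonempty subset of the fixed interval $Q$. So this part is $O(\mathcal N/R)$.

Divide by $\ell-1$ and let $\varepsilon\to0$. This proves (3.9).

**Step 4: low degrees.** The shapes of degree $k$ are the lattice points of the cone $\mathcal C=\{y_1<\dots<y_k\}$ in $\mathbb V=\mathbb R^k/\mathbb R(1,\dots,1)$. Interpolate
$$U_R(A/R)=R^{(k-3)/2}\,\frac{w(A)-a_k}{N(R)}$$
multilinearly in the gaps $y_{i+1}-y_i$, extending it constantly to zero gaps. Choose $a_k$ so that $U_R$ has mean zero on a fixed annulus of $\mathcal C$.

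A unit change of one gap is a path of at most $k$ edges. By (3.6) and Poincaré's inequality, $U_R$ is therefore bounded in $H^1$ of every annulus of $\mathcal C$. A subsequence converges on every annulus, weakly in $H^1$ and strongly in $L^2$, to a function $U$ with
$$\|\nabla U\|_{L^2(|y|>r)}\lesssim r^{-\gamma}\qquad(0<r\le1).\tag{3.10}$$
Extend $U$ symmetrically to $\mathbb V\setminus\{0\}$.

Let $\varphi\in C_c^\infty(\mathbb V)$ be symmetric and constant near $0$, and set $\varphi_R(A)=\varphi(A/R)$. Then $(q,\partial_0\varphi_R)=0$. Up to $O(1/R)$, the function $R\,\partial_0\varphi_R(B)$ is a bounded, piecewise smooth function of $B/R$, supported in an annulus. It can be approximated in $L^2$ by the functions $\Theta$ of Step 3. Thus (3.9) and $D>0$ give
$$\int_{\mathbb V}\nabla U\cdot\nabla\varphi=0.$$

If $k=2$, this says that $U'=0$. If $k\ge3$, then (3.10) and $\gamma<1$ show that $\nabla U$ is integrable near $0$. Hence $U\in W^{1,1}_{\rm loc}(\mathbb V)$. Every test function is a limit, with bounded gradients, of test functions constant near $0$, so $U$ is harmonic on all of $\mathbb V$. Its gradient is harmonic and square integrable at infinity, and therefore vanishes.

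In both cases $U=0$. So the degree-$k$ part of $R^{-1}\|w-a\|_R$ is $o(N(R))$ for each $k\le k_0$. Together with Step 2, this contradicts (3.7). We have proved $N(R)\lesssim R^{-\gamma}$.

**Step 5: the bound on $w$.** Now (3.8) gives $N_+(R)\lesssim R^{-\gamma}$. In degree $k\le k_0$, Poincaré's inequality on annuli shows that $w$ is within $CR^{1-\gamma}$ of its shell average in $\|\cdot\|_R$. It also shows that consecutive shell averages differ by $O(R^{1-\gamma-(k-1)/2})$. These differences are summable since $\gamma>1/2$. Normalizing the limit of the averages to zero gives (3.2). ∎

Combine Theorem 3.1 with Lemma 3.2(b), and multiply $\Psi$ by $\sqrt{\chi(\rho)}$. For every $\varepsilon>0$ we obtain a function $\Psi$ of the sites of $Q$ with
$$\|\Psi\|^2\le C_\varepsilon\ell^{1+\varepsilon},\qquad\Big|\Big(\sum_{x\in Q}(c_x-D(\rho))s_x+L\Psi,\ F\Big)\Big|\le C_\varepsilon\log\ell\,\Big(\sum_{x\in Q}\|\nabla_xF\|^2\Big)^{1/2}.\tag{3.11}$$

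## 4. A bounded corrector for all densities

The function $\Psi$ depends on $\rho$ and is controlled only in $L^2(\nu_\rho)$. We now remove both limitations.

Let $\Lambda$ have $\ell$ sites, midpoint $\bar x$, density $m$, and left and right end variables $\eta^-,\eta^+$. Here $L$ and $\Gamma$ use the bonds of $\Lambda$, with any frozen exterior configuration. Put
$$X=\sum_{x\in\Lambda}(x-\bar x)\eta_x,\qquad S=\eta^--\eta^+,\qquad\bar S=\tfrac12(\eta^-+\eta^+)-m,$$
where the first sum is over sites. Note that $\nabla_xX=s_x$ and $S=\sum_xs_x$.

**Proposition 4.1.** *There is a function $\Phi$ on $\{0,1\}^\Lambda$ with $|\Phi|\le\ell$, independent of the sites within $r_0+1$ of the ends, such that*
$$Z=X+\Phi,\qquad\mathcal R=LZ-D(m)S$$
*satisfy*
$$\|\Phi\|\preceq\sqrt\ell,\qquad\|\mathcal R\|_{-1}\preceq1.\tag{4.1}$$
*Moreover, for all $m\in[0,1]$ and all functions $h$,*
$$\langle h^2\Gamma(Z)\rangle\lesssim(\ell\chi(m)+\log\ell)\|h\|^2+\ell^3\mathcal E(h).\tag{4.2}$$

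*Proof.* Partition the bonds, except $O(1)$ at each end, into $O(\log\ell)$ intervals $Q$. We require an interval with $r$ bonds to have $r$ larger than a fixed constant, and to lie at distance between $10r$ and $40r$ from $\Lambda^c$. The $r$-neighbourhoods $Q^+$ then have bounded overlap.

Let $m^+$ be the density in $Q^+$, and $L^+$ the generator in $Q^+$ with empty exterior. Define
$$W_Q=\sum_{x\in Q}(c_x-D(m^+))s_x,\qquad\tau=r/\log^2r,\qquad\phi=(\tau^{-1}-L^+)^{-1}W_Q .$$
Let $\Phi_Q$ be $\phi$ truncated to $[-r,r]$, and let $\Phi=\sum_Q\Phi_Q$. Then $|\phi|\lesssim r^2$ and $|\Phi|\le\ell$.

*Locality.* Consider two configurations that differ only within $r_0+1$ of the ends of $Q^+$. Under the basic coupling, the discrepancies advance by bounded steps at a bounded rate. They reach the $r_0$-neighbourhood of $Q$ before an independent exponential time of mean $\tau$ with probability at most $2e^{-cr/\tau}$.

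The two values of $D(m^+)$ differ by $O(1/r)$, and they multiply the resolvent of $\sum_{x\in Q}s_x$, which is at most $\tau$ in absolute value. So the two values of $\phi$ differ by $O(1)$. Hence $\nabla_x\Phi_Q=O(1)$ at the $O(1)$ bonds where $L\Phi_Q$ and $L^+\Phi_Q$ differ.

*Proof of (4.1).* Work first under $\nu_\rho$ on $Q^+$. Replacing $D(\rho)$ by $D(m^+)$ in (3.11) costs $O(1)$ in $\|\cdot\|_{-1}$, by (2.1) and $rE(m^+-\rho)^2\lesssim1$. Test the identity
$$(\tau^{-1}-L^+)(\phi-\Psi)=W_Q+L^+\Psi-\tau^{-1}\Psi$$
against $\phi-\Psi$. This gives $\tau^{-1}\|\phi-\Psi\|^2+\mathcal E(\phi-\Psi)\le C_\varepsilon r^{2\varepsilon}$. Thus $\|\phi\|^2\preceq r$ and $\|W_Q+L^+\phi\|_{-1}\preceq1$.

Next test the equation for $\phi$ against $\phi-\Phi_Q$, which is a nondecreasing 1-Lipschitz function of $\phi$ vanishing on $[-r,r]$. We obtain
$$\mathcal E(\phi-\Phi_Q)\lesssim r\,\nu_\rho(|\phi|>r)\preceq1.$$
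By (2.1), $W_Q+L^+\Phi_Q$ is therefore a sum of odd functions $\xi_x$ of the sites of $Q^+$, with $\sum E_{\nu_\rho}\xi_x^2\preceq1$. Take $\rho=m$. By (S3), this bound and $\|\Phi_Q\|^2\preceq r$ also hold under $\langle\cdot\rangle$.

Up to $O(\log\ell)$ bounded odd terms,
$$\mathcal R=\sum_Q\Big[W_Q+L^+\Phi_Q+(D(m^+)-D(m))\sum_{x\in Q}s_x\Big].$$
The last term in the bracket has bounded $\|\cdot\|_{-1}$ norm by (S2). This proves (4.1).

*Proof of (4.2).* For $\psi=\phi$ or $\psi=\Phi_Q$, put
$$\mathsf G(\psi)=\sum_{x\in Q^+}\langle h^2(\nabla_x\psi)^2\rangle,\qquad\mathsf s=\sum_{x\in Q}\langle h^2s_x^2\rangle,\qquad\mathsf e=\sum_{x\in Q^+}\|\nabla_xh\|^2.$$
Test the equation for $\phi$ against $h^2\psi$. Since $\phi\psi\ge0$ and $\nabla_x\phi\nabla_x\psi\ge(\nabla_x\psi)^2$,
$$\mathsf G(\psi)\lesssim\sqrt{\mathsf s\,\mathsf G(\psi)}+\|\psi\|_\infty\sqrt{(\mathsf G(\phi)+\mathsf s)\,\mathsf e}.$$
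The choice $\psi=\phi$ gives $\mathsf G(\phi)\lesssim\mathsf s+r^4\mathsf e$. The choice $\psi=\Phi_Q$ then gives $\mathsf G(\Phi_Q)\lesssim\mathsf s+r^3\mathsf e$. Sum over $Q$, using bounded overlap, locality, and $\sum_xs_x^2\le4\ell\chi(m)$. ∎

By (4.2) and (S1),
$$\langle\Gamma(Z)\rangle\lesssim\ell,\qquad\|\Gamma(Z,X)\|\lesssim\ell,\qquad\langle F^2(\ell+\Gamma(Z))\rangle\lesssim\ell^3\mathcal E(F)\ \text{ if }\langle F\rangle=0.\tag{4.3}$$

## 5. The energy of the corrector

Put $\bar\Gamma=\Gamma(Z)-\langle\Gamma(Z)\rangle$ and $d_\ell(m)=\frac12\langle\Gamma(Z)\rangle-\ell\sigma(m)$.

**Proposition 5.1.**

*(a) $d_\ell(m)=-\langle Z\mathcal R\rangle\preceq1$.*

*(b) $\|\bar\Gamma\|_{-1}\preceq\ell^{7/4}$.*

*(c) $|\langle Z\bar\Gamma\rangle|+|\langle Z^2\mathcal R\rangle|\preceq\ell^{19/10}$.*

The exponents in (b) and (c) are below 2. This is what will allow blocks longer than $\sqrt n$.

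*Proof.* The product rule gives
$$\langle F\,\Gamma(Z,G)\rangle+\langle G\,\Gamma(Z,F)\rangle=-2\langle(D(m)S+\mathcal R)FG\rangle.\tag{5.1}$$
If $F$ does not depend on the two end sites, exchanging them gives
$$\langle SF\rangle=0,\qquad\langle SXF\rangle=-\tfrac{\ell-1}2\langle S^2F\rangle.\tag{5.2}$$
Also $\langle SX^2\rangle=0$ by reflection. Hence
$$\langle ZS\rangle=-\ell\chi(m),\qquad\langle Z^2S\rangle\preceq\ell^{3/2}.\tag{5.3}$$
By (S2), $|X|\le\ell^{3/2}\log\ell$ outside an event of superpolynomially small probability. All our functions are polynomially bounded, so we may use this bound inside expectations.

*Subdivision.* Split $\Lambda$ into $k$ intervals whose lengths $\ell_j$ differ by at most one. Give them the objects $m_j,X_j,\Phi_j,Z_j,\Gamma_j,S_j,\mathcal R_j$, defined with empty exterior. Given the densities $m_j$, the intervals are independent and uniformly distributed.

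If $m\in K$, then $m_j$ leaves a slightly larger compact set with probability at most $2e^{-c\ell_j}$. These events are harmless in all estimates below. Since $\sum\ell_j(m_j-m)=0$, Taylor's formula and (S2) give
$$\Big\|\sum_j\ell_j\sigma(m_j)-\ell\sigma(m)\Big\|\lesssim k.\tag{5.4}$$

Let $\psi=\sum\Phi_j-\Phi$ and $Z'=Z+\psi$. Pointwise,
$$\Gamma(Z')=\sum_j\Gamma_j(Z_j)+O(k),\qquad\Gamma(Z',X)=\sum_j\Gamma_j(Z_j,X_j)+O(k).$$
Up to bounded odd terms at $O(k)$ bonds,
$$L\psi=\sum_j\big[\mathcal R_j+(D(m_j)-D(m))S_j\big]-\mathcal R.$$
Different intervals use disjoint bonds, so (2.1) and (4.1) give
$$\mathcal E(\psi)\le C_\varepsilon\big(\ell^\varepsilon+k(\ell/k)^\varepsilon\big),\qquad\|\psi\|\preceq\sqrt{k\ell}.\tag{5.5}$$

*(a)* The identity follows from (5.1) with $F=1$, $G=Z$, and (5.3). It gives the preliminary bound $d_\ell\preceq\sqrt\ell$. Next,
$$\langle\Gamma(Z')\rangle=\langle\Gamma(Z)\rangle-4\langle\mathcal R\psi\rangle+\langle\Gamma(\psi)\rangle .$$
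With (5.4) and (5.5), this yields
$$d_\ell(m)=\sum_j\langle d_{\ell_j}(m_j)\rangle+O\big(\ell^\varepsilon+k(\ell/k)^\varepsilon\big).\tag{5.6}$$

First fix $\ell_j=\ell'$, divide by $k$, and let $k\to\infty$ with $m\to\rho$. The preliminary bound makes the left side vanish. So $E_{\nu_\rho}d_{\ell'}=O(\ell'^\varepsilon)$, uniformly for $\rho\in K$.

Now suppose that $d_\ell\preceq\ell^b$ on every compact set. By (S3),
$$\langle d_{\ell_j}(m_j)\rangle-E_{\nu_m}d_{\ell_j}\preceq k^{-1}(\ell/k)^b.$$
Then (5.6) gives $d_\ell\preceq k+(\ell/k)^b$. Optimizing $k$ improves $b$ to $b/(1+b)$. Starting from $1/2$, we reach any positive exponent in finitely many steps.

*(b)* Take $k\approx\sqrt\ell$. Given the densities, $\Gamma_j(Z_j,X_j)$ has variance $O(\ell^2/k^2)$ by (4.3). By (5.1), its mean differs from $2\ell_j\sigma(m_j)$ by $\preceq\sqrt{\ell/k}$. Also $\|\Gamma(\psi,X)\|\preceq\sqrt{k\ell}$. With (5.4),
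$$\|\Gamma(Z,X)-2\ell\sigma(m)\|\preceq\ell/\sqrt k+\sqrt{k\ell}\lesssim\ell^{3/4}.$$

Let $\langle F\rangle=0$ and $\mathcal E(F)=1$. By (S1), $\langle F\Gamma(Z,X)\rangle\preceq\ell^{7/4}$. By (5.1),
$$\langle F\Gamma(Z,\Phi)\rangle=-\langle\Phi\Gamma(Z,F)\rangle-2D(m)\langle SF\Phi\rangle-2\langle\mathcal RF\Phi\rangle.$$
Each term is $\preceq\ell^{3/2}$. For the first use $|\Phi|\le\ell$. For the second use (4.1) and (S1). For the third use $\mathcal E(F\Phi)\lesssim\ell^3$, which follows from (4.3).

*(c)* By (5.1), $\langle Z^2\mathcal R\rangle=-\langle Z\Gamma(Z)\rangle-D(m)\langle Z^2S\rangle$. Also $\langle Z\rangle\langle\Gamma(Z)\rangle\preceq\ell^{3/2}$. So it suffices to bound $\langle Z\Gamma(Z)\rangle$. By (5.1) and (5.2),
$$\langle\Phi\Gamma(Z)\rangle=\langle\Phi\Gamma(Z,X)\rangle-\langle\mathcal R\Phi^2\rangle\preceq\ell^{3/2}.$$

It remains to treat $\langle X\Gamma(Z)\rangle$. We have $\Gamma(Z')-\Gamma(Z)=2\Gamma(Z,\psi)+\Gamma(\psi)$ and $\langle X\Gamma(\psi)\rangle\preceq k\ell^{3/2}$. By (5.1), (5.2), (5.5) and $\mathcal E(X\psi)\preceq k\ell^3$,
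$$\langle X\Gamma(Z,\psi)\rangle=-\langle\psi\Gamma(Z,X)\rangle-2\langle(D(m)S+\mathcal R)X\psi\rangle\preceq k\ell^{3/2}.$$
We may therefore replace $\Gamma(Z)$ by $\sum\Gamma_j(Z_j)$ at a cost $\preceq k\ell^{3/2}$.

Write $X=\sum X_j+X^*$, where $X^*$ is the conditional mean of $X$ given the densities. By conditional independence, the $X_j$ contribute
$$\sum_j\langle X_j\Gamma_j(Z_j)\rangle\preceq k(\ell/k)^{5/2}.$$
By (a) and (5.4), the conditional mean of $\sum\Gamma_j(Z_j)$ is within $\preceq k$ of a constant in $L^2$. So $X^*$ contributes $\preceq k\ell^{3/2}$. Take $k\approx\ell^{2/5}$. ∎

## 6. One block out of equilibrium

From now on $\ell\asymp n^{0.51}$. Let $|p|\le C/n$. Let $E$ denote expectation under an arbitrary probability density $f$ with respect to $\langle\cdot\rangle$. Put
$$u_x=2\,\frac{f(\eta^x)-f(\eta)}{f(\eta^x)+f(\eta)},\qquad J=n^2\sum_{x\in\Lambda}E(u_x-p\nabla_xZ)^2,$$
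with $0/0=0$. Thus $J$ is a Fisher information relative to the tilt $e^{pZ}$. For odd $\xi_x$,
$$E\xi_x=-\tfrac12E[\xi_xu_x].\tag{6.1}$$

**Proposition 6.1.** *For large $n$ and all $m$,*
$$n^2\sum_xEu_x^2\lesssim\ell+J,\qquad E\Gamma(Z)\lesssim\ell\chi(m)+\log\ell+\ell^3n^{-2}(\ell+J).\tag{6.2}$$
*For $m\in K$,*
$$n|E\mathcal R|+|E\Gamma(Z)-2\ell\sigma(m)|+\ell|E\bar S|\preceq\sqrt{1+J}+n^{-1/5}J,\tag{6.3}$$
$$n|ES+p\ell\chi(m)|\lesssim\sqrt{\ell(1+J)}+n^{-1/5}J.\tag{6.4}$$

*Proof.* Let $h=\sqrt f$. Then
$$n^2\mathcal E(h)\le n^2\sum Eu_x^2\lesssim J+E\Gamma(Z).$$
Insert (4.2) and absorb, using $\ell^3=o(n^2)$. This proves (6.2).

Let $\tilde Z$ be $Z$ with $X$ truncated at $\pm\ell^{3/2}\log\ell$. Put $h_0=e^{p\tilde Z/2}$, which tends to 1 uniformly. Write
$$h=ah_0+\psi,\qquad a=\langle h\rangle/\langle h_0\rangle,\qquad\langle\psi\rangle=0.$$
We have $1-\langle h\rangle^2\lesssim\ell^2\mathcal E(h)$ and $\langle h_0\rangle=1+O(\ell^3/n^2)$. Hence
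$$a\le2,\qquad|a^2-1|\lesssim\ell^2n^{-2}(\ell+J).\tag{6.5}$$

For $|t|\le1$, the identity $f(\eta^x)-e^tf=\frac14(1+e^t)(f+f(\eta^x))(u_x-2\tanh\frac t2)$ implies
$$(h(\eta^x)-e^{t/2}h)^2\lesssim(f+f(\eta^x))\big[(u_x-t)^2+t^6\big].$$
Take $t=p\nabla_xZ=O(\ell/n)$ and use (6.2):
$$n^2\sum_x\|h(\eta^x)-e^{p\nabla_xZ/2}h\|^2\lesssim1+J.$$
The same expression for $h_0$ is superpolynomially small, so the bound also holds for $\psi$. Consequently
$$n^2\mathcal E(\psi)\lesssim1+J+\langle\psi^2\Gamma(Z)\rangle.$$
By (4.3) the last term can be absorbed. Using (4.3) once more for $h_0\psi$, we get
$$n^2\mathcal E(\psi)+n^2\mathcal E(h_0\psi)\lesssim1+J.\tag{6.6}$$

Taylor's formula gives
$$\mathcal E\big(h_0^2-pZ-\tfrac12p^2Z^2\big)^{1/2}\lesssim\ell^{7/2}n^{-3}\log^2\ell\lesssim1/n.$$
Let $V$ have mean zero and satisfy $|\langle\psi^2V\rangle|\le B\,\mathcal E(\psi)$. Expanding $f=a^2h_0^2+2ah_0\psi+\psi^2$ and using (6.6),
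$$\Big|EV-a^2\big(p\langle ZV\rangle+\tfrac12p^2\langle Z^2V\rangle\big)\Big|\lesssim\frac{\|V\|_{-1}}n\sqrt{1+J}+\frac B{n^2}(1+J).\tag{6.7}$$

We apply this with the following bounds. They hold up to factors $\ell^\varepsilon$, except that $\|S\|_{-1}\le\sqrt\ell$ and $\langle ZS\rangle=-\ell\chi(m)$ hold exactly.

| $V$ | $\Vert V\Vert_{-1}$ | $B$ | $\langle ZV\rangle$ | $\langle Z^2V\rangle$ |
|---|---|---|---|---|
| $\mathcal R$ | $1$ | $\ell^{3/2}$ | $1$ | $\ell^{19/10}$ |
| $\bar\Gamma$ | $\ell^{7/4}$ | $\ell^3$ | $\ell^{19/10}$ | $\ell^{15/4}$ |
| $\bar S$ | $\ell^{1/2}$ | $\ell^{3/2}$ | $\ell^{1/2}$ | $\ell^{5/2}$ |
| $S$ | $\ell^{1/2}$ | $\ell^{3/2}$ | $-\ell\chi(m)$ | $\ell^{3/2}$ |

The values of $B$ follow from (4.3). For $\mathcal R,\bar S,S$ we also use that each is a sum of odd terms with $\sum\xi_x^2\lesssim\ell+\Gamma(Z)$. The other entries follow from (4.1), Proposition 5.1, (5.3), the identity $\langle X\bar S\rangle=0$, and $\mathcal E(Z^2)\preceq\ell^4$.

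Since $\ell^{19/10}\le n$, $\ell^{15/4}\le n^2$ and $\ell^{3/2}/n\lesssim n^{-0.23}$, (6.7) gives (6.3). Together with (6.5), it gives (6.4). ∎

For every $m$, (6.1) and (6.2) also give the crude bound
$$n\Big|E\sum_xv_xs_x\Big|\lesssim\sqrt{\ell(\ell+J)}\qquad\text{for constants }|v_x|\le1.\tag{6.8}$$
It applies to $S$, $\bar S$, $\eta^\pm-m$ and $X/\ell^2$.

## 7. The drift and the entropy

Divide the sites into $M=\lfloor n^{0.49}\rfloor$ consecutive blocks of lengths $\ell_i\in\{\ell,\ell+1\}$. Call the bonds between blocks *links*. Put
$$y_i=n^{-1}\sum_{j\le i}\ell_j,\qquad z_i=\tfrac12(y_{i-1}+y_i),\qquad\delta_i=m_i-\rho(z_i),\qquad\mathcal Q=\sum_i\ell_i\delta_i^2 .$$
Time is suppressed. For smooth $G$, define
$$V_G=\sum_i\Big[\frac{G(y_{i-1})+G(y_i)}2\,\ell_im_i+p_i(G)Z_i\Big],\qquad p_i(G)=\frac{G(y_i)-G(y_{i-1})}{\ell_i-1}.$$
Then $\nabla_xV_G=p_i(G)\nabla_xZ_i$ inside block $i$, and $\nabla_xV_G=0$ on links. The coefficients of $\eta_1,\eta_n$ in $V_G$ are $G(0),G(1)$. Moreover,
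$$V_G=\sum_xG(x/n)\eta_x+O(\ell^2/n),\qquad np_i(G)=G'(z_i)+O(1/\ell).\tag{7.1}$$
Let $\lambda=\log\frac\rho{1-\rho}$ and $U=V_\lambda$.

Let $b$ range over all moves, both exchanges and flips, with rates $c_b$. For a probability measure $\mu$, with expectation $E$, put
$$u_b=2\tanh\big(\tfrac12\nabla_b\log(c_b\mu)\big).$$
For exchanges this agrees with Section 6. If $\xi$ is odd under $b$, then
$$E[c_b\xi]=-\tfrac12E[c_b\xi u_b].\tag{7.2}$$
Define
$$\mathcal I=\mathcal I(\mu)=n^2\sum_{\text{bonds}}E\big[c_x(u_x-\nabla_xU)^2\big]+n^2\sum_{\text{flips}}E[c_bu_b^2].$$

We apply Section 6 to block $i$, with $p=p_i(\lambda)$, conditionally on $m_i$ and on the configuration outside the block. The resulting random variables $J_i$ satisfy
$$\sum_iEJ_i+n^2\sum_{\text{links}}Eu_x^2+n^{2-\theta}\sum_{\text{flips}}Eu_b^2\lesssim\mathcal I,\qquad n^2\sum_{\text{bonds}}Eu_x^2\lesssim n+\mathcal I.\tag{7.3}$$

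Call a quantity *negligible* if its expectation is bounded in absolute value by
$$o(1)\big(\sqrt n+\mathcal I+E\mathcal Q\big).$$
Call it *admissible* if this holds after adding $CE\mathcal Q+C\sqrt{\mathcal I\,E\mathcal Q}$. In this section these bounds are uniform over all $\mu$ and all times. We write $\approx$ for equality up to an admissible function.

**Lemma 7.1.** *Let $a_i$ be uniformly bounded functions of the block densities. Then $\sum a_iF_i$ is negligible for each of*
$$F_i=n\mathcal R_i,\quad\Gamma_i(Z_i)-2\ell_i\sigma(m_i),\quad\ell\bar S_i,\quad nS_i/\ell,\quad X_i/n .$$
*It is admissible for $F_i=n\delta_i\big(S_i+p_i(\lambda)\ell_i\chi(m_i)\big)$.*

*Proof.* The cases $nS_i/\ell$ and $X_i/n$ follow from (6.8), which bounds their conditional means by $C(1+J_i/\ell)$.

For the first three cases take $K=[\kappa,1-\kappa]$ with $\kappa$ small. By (6.3), the blocks with $m_i\in K$ contribute at most
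$$C\ell^\varepsilon\big(\sqrt{M(M+\mathcal I)}+n^{-1/5}\mathcal I\big),$$
which is negligible. If $m_i\notin K$, then $|\delta_i|$ is bounded below independently of $\kappa$. By (6.1), (6.2) and (6.8), such a block contributes at most $C(\sqrt\kappa+o(1))(\ell\delta_i^2+J_i)$. Let $n\to\infty$ and then $\kappa\to0$.

For the last assertion fix $\kappa$. Use (6.4) if $m_i\in K$ and (6.8) otherwise. ∎

**Proposition 7.2.** *Let $L$ be the exchange part of $L_n$. Uniformly for $G$ bounded in $C^4$,*
$$n^2LV_G\approx-n\int D(\rho)\rho'G'+\sqrt n\,Y^n\big(D(\rho)G''\big),\tag{7.4}$$
$$\tfrac12n^2\Gamma(V_G)\approx n\int\sigma(\rho)G'^2+\sqrt n\,Y^n\big(\sigma'(\rho)G'^2\big).\tag{7.5}$$

*Proof.* For $F\in C^2$, Taylor's formula and the case $X_i/n$ of Lemma 7.1 give
$$\sqrt n\,Y^n(F)\approx\sum\ell_iF(z_i)\delta_i .$$
Also $\sum\ell_iF(z_i)=n\int F+O(\ell^2/n)$. By Lemma 7.1, the left side of (7.5) is $\approx\sum\ell_iG'(z_i)^2\sigma(m_i)$. Expanding $\sigma$ around $\rho(z_i)$ proves (7.5).

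For (7.4), put $a=D(\rho)G'$. By Lemma 7.1,
$$n^2LV_G=n^2\sum_ip_i(G)\big(D(m_i)S_i+\mathcal R_i\big)\approx n\sum_ia(z_i)S_i+n\sum_iG'(z_i)\big(D(m_i)-D(\rho(z_i))\big)S_i .$$
By the last assertion of that lemma and $\chi(\rho)\lambda'=\rho'$, the second sum is
$$\approx-\sum_i\ell_i\big(G'D'(\rho)\rho'\big)(z_i)\,\delta_i.$$

In the first sum, replace $a(z_i)$ by the mean of $a(y_{i-1})$ and $a(y_i)$. The difference is $O(\ell^2/n^2)=O(1/\ell)$, so the cost is negligible. Then use
$$\tfrac{a_-+a_+}2(k^--k^+)=a_-k^--a_+k^++(a_+-a_-)\tfrac{k^-+k^+}2\tag{7.6}$$
with $k^\pm=\eta_i^\pm$. By (7.2) and (7.3), the resulting link terms $na(y_i)s_x$ have total expectation $O(\sqrt{M\mathcal I})$. Likewise $nE(\eta_1-\alpha)$ and $nE(\eta_n-\beta)$ are $O(n^{\theta/2}\sqrt{\mathcal I})$. These are negligible because $\theta<1/2$.

The first sum is therefore
$$\approx n\big(a(0)\rho(0)-a(1)\rho(1)\big)+\sum_i\ell_ia'(z_i)m_i\approx-n\int a\rho'+\sum_i\ell_ia'(z_i)\delta_i .$$
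Finally, $a'-G'D'(\rho)\rho'=D(\rho)G''$. ∎

Now define
$$\mathcal H(t)=E_{\mu_t}[\log\mu_t-U_t]+\sum_x\log\big(1+e^{\lambda(t,x/n)}\big).$$
By (7.1), $\mathcal H(t)=H(\mu_t|\nu_t)+O(\ell^2/n)$.

**Proposition 7.3.** *For any initial law and $t>0$,*
$$\mathcal H'(t)\le-\tfrac14\mathcal I(\mu_t)+CE_{\mu_t}\mathcal Q+o(\sqrt n).\tag{7.7}$$

*Proof.* We have
$$\mathcal H'=n^2EL_n(\log\mu_t-U)-\sqrt n\,EY^n(\partial_t\lambda)+O(\ell^2/n).$$
By (7.2) and $u_b\nabla_b\log(c_b\mu)\ge u_b^2$,
$$E[c_b\nabla_b\log(c_b\mu)]\le-\tfrac12E[c_bu_b^2].$$
For a flip, $\nabla_b\log c_b=-\nabla_bU$, so this already bounds its contribution. The exchanges contribute at most
$$-\tfrac12\sum_xE[c_xu_x(u_x-\nabla_xU)]=-\tfrac12\sum_xE[c_x(u_x-\nabla_xU)^2]+E\big[LU+\tfrac12\Gamma(U)\big].$$

Apply Proposition 7.2 with $G=\lambda$. The terms of order $n$ cancel because $D\rho'=\sigma\lambda'$. The terms linear in $Y^n$ cancel because the hydrodynamic equation reads $\partial_t\lambda=D\lambda''+\sigma'(\rho)\lambda'^2$. Thus $\mathcal H'$ is at most $-\frac12\mathcal I$ plus the mean of an admissible function. Young's inequality gives (7.7). ∎

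The entropy inequality and Hoeffding's inequality give $E\mathcal Q\lesssim H(\mu_t|\nu_t)+M$. Under the hypothesis of Theorem A, Gronwall's lemma now yields
$$\sup_{t\le T}H(\mu_t|\nu_t)=o(\sqrt n),$$
$$\int_0^T\big(\mathcal I(\mu_t)+E_{\mu_t}\mathcal Q\big)\,dt=o(\sqrt n).\tag{7.8}$$

## 8. The steady state

Gronwall's lemma gives no information on the steady state. We use the monotonicity of $\Pi$ instead.

**Proposition 8.1.** *For the stationary measure and $\rho=\bar\rho$, we have $\mathcal I+E\mathcal Q=o(\sqrt n)$.*

*Proof.* Here $\mathcal H'=0$, so (7.7) gives $\mathcal I\lesssim E\mathcal Q+o(\sqrt n)$. It suffices to prove that $\mathcal Q$ is negligible under this measure.

**Step 1: two moment bounds.** Splitting $F$ into its even and odd parts in (7.2) gives
$$|E[Fs_x]|\le E|Fu_x|+E|\nabla_xF|.\tag{8.1}$$
The same holds for a flip, with $\eta_1-\alpha$ or $\eta_n-\beta$ in place of $s_x$.

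Write $X_i=\sum v_xs_x$ with $|v_x|\le\ell_i^2$, and apply (8.1) with $F=X_i$. This gives $EX_i^2\lesssim\ell^3+\ell^5\sum Eu_x^2$, where the sum is over the block.

Similarly, $\Delta_i=m_{i+1}-m_i$ is a sum $\sum v_xs_x$ over two blocks with $|v_x|\le1$. Among these bonds it changes only at the link, by $O(1/\ell)$. Hence $E\Delta_i^2\lesssim\ell^{-1}+\ell\sum Eu_x^2$. By (7.3),
$$n^{-2}\sum_iEZ_i^2=o(\sqrt n+\mathcal I),\qquad\mathcal P:=\ell\sum_iE\Delta_i^2=o(\sqrt n+\mathcal I).\tag{8.2}$$

**Step 2: a corrected $H^{-1}$ norm.** Let $w_i=\ell_i-1$. Define heights
$$h_i=h_0+\sum_{j\le i}\ell_j\delta_j,\qquad\bar h_i=\tfrac12(h_{i-1}+h_i),$$
with $h_0$ chosen so that $\sum w_i\bar h_i=0$. They depend only on the block densities, and
$$|h_i|\le\min\{n,\sqrt{n\mathcal Q}\}.$$
Put $\zeta_i=Z_i/w_i-\sum_jZ_j/\sum_jw_j$ and
$$\mathcal W=\tfrac12\sum_iw_i\bar h_i^2-\sum_i\bar h_iZ_i=\tfrac12\sum_iw_i\big[(\bar h_i-\zeta_i)^2-\zeta_i^2\big].$$

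Exchanges inside blocks contribute $-\sum\bar h_i(D(m_i)S_i+\mathcal R_i)$ to $L_n\mathcal W$.

To treat the other moves, consider the numbers $\sum_{j<i}\ell_j\delta_j+\frac12\ell_i\delta_i-Z_i/w_i$. They are unchanged by link exchanges and by the right flip, and the left flip shifts all of them equally. So these moves preserve $\bar h_i-\zeta_i$. They change $Z_i/w_i$ only in the adjacent blocks, by $\pm\frac12$. Summing over these moves,
$$\sum_b(\nabla_b\mathcal W)^2\lesssim M\ell^2+\sum_iZ_i^2.$$
By (7.2), (7.3) and (8.2), their contribution is negligible.

Since $EL_n\mathcal W=0$, Lemma 7.1 shows that
$$\sum_i\bar h_iD(m_i)S_i\quad\text{is negligible.}\tag{8.3}$$

**Step 3: summation by parts.** Put
$$k_i^-=\Pi(m_i)+D(m_i)(\eta_i^--m_i)-\Pi(\bar\rho(y_{i-1})),$$
$$k_i^+=\Pi(m_i)+D(m_i)(\eta_i^+-m_i)-\Pi(\bar\rho(y_i)).$$
The function $\Pi(\bar\rho)$ is affine, and $\sum\ell_i\bar h_i/n=\sum\bar h_i/n=O(M)$. So the sum in (8.3) equals $\sum\bar h_i(k_i^--k_i^+)+O(M)$. By (7.6), this last sum is
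$$\sum_i\ell_i\delta_i\big[\Pi(m_i)-\Pi(\bar\rho(z_i))\big]+\sum_i\ell_i\delta_iD(m_i)\bar S_i+\sum_{i<M}h_i(k_{i+1}^--k_i^+)+h_0k_1^--h_Mk_M^+ .$$
The first term is at least $(\min D)\mathcal Q$. The second is negligible by Lemma 7.1. It remains to show that the others are negligible.

**Step 4: links.** Let $\bar D_i=\int_0^1D(m_i+t\Delta_i)\,dt$, and let $x$ be the link after block $i$. Then
$$k_{i+1}^--k_i^+=-\bar D_is_x+(D(m_{i+1})-\bar D_i)(\eta_{i+1}^--m_{i+1})-(D(m_i)-\bar D_i)(\eta_i^+-m_i).$$
By Cauchy–Schwarz,
$$\sum_iE|h_i\Delta_i|\lesssim(n/\ell)\sqrt{\mathcal P\,E\mathcal Q}.\tag{8.4}$$
The last two terms in the identity have coefficients $O(|\Delta_i|)$ that depend only on block densities. By (6.8) and (8.4), they contribute $O(\sqrt{\mathcal P\,E\mathcal Q}+\sqrt{\mathcal P\mathcal I})$, which is negligible.

For the first term, note that $\bar D_i$ is a smooth symmetric function of $(m_i,m_{i+1})$. The exchange changes this pair by $\pm(1/\ell_i,-1/\ell_{i+1})$. So $|\nabla_x\bar D_i|\lesssim|\Delta_i|/\ell+\ell^{-2}$. Since $\ell^2\ge n$,
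$$|\nabla_x(h_i\bar D_i)|\lesssim1+|h_i\Delta_i|/\ell.$$
By (8.1) and (8.4), this term contributes $O(\sqrt{M\mathcal I}+M+\sqrt{\mathcal P\,E\mathcal Q})$, which is negligible.

**Step 5: reservoirs.** With $\bar D_0=\int_0^1D(\alpha+t(m_1-\alpha))\,dt$,
$$k_1^-=\bar D_0(\eta_1-\alpha)+(D(m_1)-\bar D_0)(\eta_1-m_1).$$
The left flip changes $h_0\bar D_0$ by $O(M)$. By (8.1), (7.3) and (6.8),
$$|E[h_0k_1^-]|\lesssim M+\sqrt{n^{\theta-1}\,\mathcal I\,E\mathcal Q}+\sqrt{(\ell/n)(\ell+\mathcal I)\,E\mathcal Q}.$$
This is negligible. The right end is treated in the same way. ∎

Thus (7.8) also holds for the stationary process.

## 9. Proofs of the theorems

So far we have bounded expectations. The next lemma converts these bounds to pathwise ones, using the forward–backward martingale decomposition of Lyons and Zheng [19].

**Lemma 9.1.** *Assume (7.8). If $F_t$ is admissible, uniformly over all measures and all $t\le T$, then*
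$$\mathbb E\sup_{t\le T}\Big|\int_0^tF_s(\eta(s))\,ds\Big|=o(\sqrt n).$$

*Proof.* The supremum equals $\int_0^T\zeta_sF_s\,ds$, where $\zeta_s=\pm1_{s\le t^*}$ for a random time $t^*$ and a random sign. Let $\psi_s(\eta)=\mathbb E[\zeta_s\mid\eta(s)=\eta]\in[-1,1]$. We claim that
$$\mathsf K:=n^2\int_0^T\sum_bE_{\mu_s}\big[c_b(\nabla_b\psi_s)^2\big]\,ds\le C.$$

The time-reversed chain has rates $n^2\hat c_b$, where $\hat c_b(\eta)=c_b(\eta^b)\mu_s(\eta^b)/\mu_s(\eta)$. Take the compensated sum of the jumps of $\psi_s(\eta(s))$ caused by moves of the chain, once forwards and once backwards in time. Both are martingales with terminal second moment $\mathsf K$. When their increments over $[0,t]$ are added, the jumps cancel. Doob's inequality therefore gives
$$\mathbb E\sup_{t\le T}\Big|n^2\int_0^t\sum_b(c_b+\hat c_b)\nabla_b\psi_s\,ds\Big|\lesssim\sqrt{\mathsf K}.$$
On the other hand,
$$E_{\mu_s}\big[\psi_s(c_b+\hat c_b)\nabla_b\psi_s\big]=-E_{\mu_s}\big[c_b(\nabla_b\psi_s)^2\big].$$
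Integrating against $\zeta_s$ thus gives $\mathsf K\lesssim\sqrt{\mathsf K}$, which proves the claim.

Let $\mu'_s$ be the probability measure proportional to $(2+\psi_s)\mu_s$. Then $\mu_s'\le3\mu_s$, and the two versions of $u_b$ differ by at most $|\nabla_b\psi_s|$. So (7.8) holds for $\mu_s'$ as well. The quantity to be bounded is
$$\int_0^TE_{\mu_s}[\psi_sF_s]\,ds=\int_0^T\Big(E_{\mu_s}[2+\psi_s]\,E_{\mu'_s}F_s-2E_{\mu_s}F_s\Big)ds.$$
This is $o(\sqrt n)$ by admissibility. ∎

Let $G_t$ be periodic, or vanish at $0$ and $1$ in the open system. In the latter case flips do not change $V_{G_t}$. Apply Dynkin's formula to $n^{-1/2}(V_{G_t}-n\int G_t\rho_t)$. By (7.1), (7.4) and Lemma 9.1,
$$Y^n_t(G_t)=Y_0^n(G_0)+\int_0^tY^n_s\big(\partial_sG_s+D(\rho_s)G_s''\big)\,ds+\mathcal M^n_t(G)+\epsilon^n_t,\tag{9.1}$$
where $\mathbb E\sup_t|\epsilon_t^n|\to0$. The convergence is uniform when $\|G_t\|_{C^4}+\|\partial_tG_t\|_{C^2}$ is bounded.

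The martingale $\mathcal M^n(G)$ has jumps $O(\ell n^{-3/2})$. Its predictable bracket is $n\int_0^t\Gamma(V_{G_s})\,ds$. For Lipschitz $F$ we have $|Y^n(F)|\lesssim\sqrt{\mathcal Q}+\ell/\sqrt n$. By (7.5), (7.8) and Lemma 9.1, the bracket therefore converges in $L^1$, with the same uniformity, to
$$\int_0^t\!\!\int_0^12\sigma(\rho_s)(G_s')^2\,dy\,ds.$$
By linearity in $G$ and the martingale central limit theorem, these martingales converge jointly to the corresponding white-noise integrals. The same holds conditionally on any time-zero events with probabilities bounded below. So the limit noise is independent of the initial field.

**Proof of Theorem A.** The entropy bound was proved in Section 7. For $F\in\mathcal T$, the function $P_{s,t}F$ is smooth up to the boundary, since all compatibility conditions hold [2]. Taking $G_s=P_{s,t}F$ in (9.1) gives
$$Y_t^n(F)=Y_0^n(P_{0,t}F)+\mathcal M_t^n(P_{\cdot,t}F)+o_{L^1}(1).\tag{9.2}$$
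This identifies the finite-dimensional limits.

For tightness, take $G_s=F$ in (9.1). Only the term $\int_0^tY_s^n(D(\rho_s)F'')\,ds$ needs attention. Since $D(\rho_s)F''\in\mathcal T$, formula (9.2) writes its integrand as a sum of three terms. Uniformly in $s$, the first is bounded by a tight random variable, the second is bounded in $L^2$, and the third tends to zero in $L^1$. The time integral is therefore tight in $C[0,T]$. ∎

**Proof of Theorem B.** Run the stationary process. By Proposition 8.1, formula (9.1) applies. The operator $\mathcal A$ is self-adjoint in $L^2(dy/D(\bar\rho))$, with spectrum in $(-\infty,-\kappa]$ for some $\kappa>0$.

On the domain of $\mathcal A^3$, put $|G|_3=\|\mathcal A^3G\|_{L^2(dy/D(\bar\rho))}$. This norm controls $\|G\|_{C^4}+\|\mathcal AG\|_{C^2}$, and $|e^{t\mathcal A}G|_3\le e^{-\kappa t}|G|_3$. Let
$$B_n=\sup_{|G|_3\le1}E|Y^n(G)|<\infty.$$
Stationarity and (9.1) with $G_s=e^{(1-s)\mathcal A}G$ give $B_n\le e^{-\kappa}B_n+C$. Hence $\sup_nB_n<\infty$.

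The initial term in (9.2) is therefore $O(e^{-\kappa t})$ in $L^1$, uniformly in $n$. Let $n\to\infty$ and then $t\to\infty$. It follows that $Y^n(F)$ converges to a centred Gaussian variable with variance
$$\int_0^\infty\!\!\int_0^12\sigma(\bar\rho)(F_t')^2\,dy\,dt,\qquad F_t=e^{t\mathcal A}F.$$
Two integrations by parts give
$$-\frac d{dt}\int\chi(\bar\rho)F_t^2=\int2\sigma(\bar\rho)(F_t')^2-\int\partial_y^2[\sigma(\bar\rho)]F_t^2 .$$
Integrating in $t$ and polarizing gives (1.2). Joint convergence follows by linearity.

Finally, the stationary current $E[c_xs_x]$ does not depend on $x$, and $EL\Phi_i=EL_n\Phi_i=0$. For $G(y)=y$ we therefore have $ELV_G=E[c_xs_x]$. By (7.4) and Proposition 8.1,
$$n^2E[c_xs_x]=n\big(\Pi(\alpha)-\Pi(\beta)\big)+o(\sqrt n).\qquad∎$$

## References

[1] M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, *Comm. Pure Appl. Math.* 40 (1987).

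[2] O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968, Chapter IV.

[3] C. Bernardin, Regularity of the diffusion coefficient for lattice gas reversible under Bernoulli measures, *Stochastic Process. Appl.* 101 (2002).

[4] C.-C. Chang, H.-T. Yau, Fluctuations of one dimensional Ginzburg–Landau models in nonequilibrium, *Comm. Math. Phys.* 145 (1992).

[5] P. Diaconis, D. Freedman, Finite exchangeable sequences, *Ann. Probab.* 8 (1980).

[6] G. Eyink, J. Lebowitz, H. Spohn, Hydrodynamics of stationary non-equilibrium states for some stochastic lattice gas models, *Comm. Math. Phys.* 132 (1990).

[7a] T. Funaki, Equilibrium fluctuations for lattice gas, in *Itô's Stochastic Calculus and Probability Theory*, Springer, 1996.

[7b] T. Funaki, C. Gu, H. Wang, Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process, arXiv:2404.12234.

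[8] T. Funaki, K. Uchiyama, H.-T. Yau, Hydrodynamic limit for lattice gas reversible under Bernoulli measures, *IMA Vol. Math. Appl.* 77 (1996).

[9] P. Gonçalves, M. Jara, R. Marinho, O. Menezes, CLT for NESS of a reaction-diffusion model, arXiv:2211.04835.

[10] P. Gonçalves, M. Jara, O. Menezes, A. Neumann, Non-equilibrium and stationary fluctuations for the SSEP with slow boundary, *Stochastic Process. Appl.* 130 (2020).

[11] P. Gonçalves, A. Neumann, M. C. Ricciuti, Fluctuations of the boundary-driven symmetric zero-range process from the NESS, arXiv:2601.04997.

[12] W. Hoeffding, Probability inequalities for sums of bounded random variables, *J. Amer. Statist. Assoc.* 58 (1963).

[13] M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

[14] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.

[15] C. Kipnis, C. Landim, S. Olla, Macroscopic properties of a stationary non-equilibrium distribution for a non-gradient interacting particle system, *Ann. Inst. H. Poincaré Probab. Statist.* 31 (1995).

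[16] C. Landim, A. Milanés, S. Olla, Stationary and nonequilibrium fluctuations in boundary driven exclusion processes, *Markov Process. Related Fields* 14 (2008).

[17] C. Landim, S. Olla, S. R. S. Varadhan, Symmetric simple exclusion process: regularity of the self-diffusion coefficient, *Comm. Math. Phys.* 224 (2001).

[18] C. Landim, S. Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.

[19] T. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, *Astérisque* 157–158 (1988).

[20] J. Quastel, Diffusion of color in the simple exclusion process, *Comm. Pure Appl. Math.* 45 (1992).

[21] F. Redig, B. van Tol, Ergodic properties of the harmonic process, arXiv:2604.17469.

[22] H. Spohn, Long range correlations for stochastic lattice gases in a non-equilibrium steady state, *J. Phys. A* 16 (1983).

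[23] H. Spohn, *Large Scale Dynamics of Interacting Particles*, Springer, 1991.

[24] S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, *Pitman Res. Notes Math.* 283 (1993).

[25] H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg–Landau models, *Lett. Math. Phys.* 22 (1991).
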